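# Simple closed geodesics and their tubes in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed negatively curved manifold of dimension $n\ge3$ contains infinitely many simple closed geodesics. In fact, non-simple closed geodesics are exponentially rare, for ordinary counting and for Gibbs weights. We also construct arbitrarily long simple closed geodesics whose embedded tubes have radius at least a constant times $(\ell\log\ell)^{-1/(n-2)}$, where $\ell$ is the length. This improves the known exponent by a factor of three, even in constant curvature.

## 1. Introduction

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature and dimension $n\ge3$. Write $M=\Gamma\backslash X$, where $X$ is the universal cover. Closed geodesics are oriented and primitive.

If a closed geodesic $\gamma$ has lift $A\subset X$, its *tube radius* is
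$$\operatorname{rad}(\gamma)=\tfrac12\min\{d(A,gA):g\in\Gamma,\ gA\ne A\}.$$
It is positive exactly when $\gamma$ is simple. In that case it is the radius of the largest embedded open tube about $\gamma$. It is also half the length of the shortest *ortholine*, that is, of a geodesic arc meeting $\gamma$ perpendicularly at both ends.

Gabai and Trnkova [GT] showed that every closed hyperbolic 3-manifold except Vol3 has a geodesic with tube radius at least $(\log 3)/2$. We ask whether every negatively curved $M$ has infinitely many geodesics with embedded tubes, and how thick these tubes can be.

### Previous results

For hyperbolic 3-manifolds, the existence of infinitely many simple closed geodesics was a question of Reid (Problem 3.16 of the K3 problem list). Chinburg and Reid [CR] had constructed examples in which all closed geodesics are simple, and Kuhlmann [K] had settled the orientable cusped case. Two independent papers settled constant curvature in 2026.

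* Luo and Marković [LM] proved that in a closed real hyperbolic $n$-manifold, most closed geodesics of length about $\ell$ have tube radius at least $\ell^{-\beta}$, for any fixed $\beta>3/(n-2)$.
* Han and Yang [HY] proved that non-simple closed geodesics are exponentially rare in finite-volume real hyperbolic manifolds of dimension at least three.

Outside constant curvature, all closed geodesics are simple for generic metrics (Rademacher [R]) and for arithmetic complex hyperbolic surfaces of second type (Douba, McReynolds, Paupert and Vittore [DMPV]). To my knowledge, even the existence of infinitely many simple closed geodesics was open for an arbitrary negatively curved metric.

### New results

Let $\mathcal P(T)$ be the set of closed geodesics of length at most $T$. Let $\Phi$ be a Hölder function on the unit tangent bundle $SM$ with topological pressure $P>0$. Let $\mathbb P_{T,\Phi}$ be the probability measure on $\mathcal P(T)$ with weights proportional to $\exp\int_\gamma\Phi$. For $\Phi=0$ this is the uniform measure, and $P$ is the topological entropy $h$.

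**Theorem A.** There are $C,\alpha,\kappa>0$, depending on $M$ and $\Phi$, such that for all large $T$ and all $r\ge0$,
$$\mathbb P_{T,\Phi}\{\operatorname{rad}(\gamma)\le r\}\le CT^2\,(r^\alpha+e^{-\kappa T}).$$
In particular, the number of simple closed geodesics of length at most $T$ is asymptotic to $e^{hT}/(hT)$. If $M$ is locally symmetric and $\Phi=0$, one can take $\alpha=n-2$.

The last assertion improves the range in [LM] to $\beta>2/(n-2)$. Suitably chosen geodesics satisfy a much stronger bound.

**Theorem B.** There is $C=C(M)$ such that, for all large $T$, some simple closed geodesic $\gamma$ has length $\ell\in[T,CT]$ and
$$\operatorname{rad}(\gamma)\ge C^{-1}(\ell\log\ell)^{-1/(n-2)}.$$

Comparing the volume of the tube with that of $M$ gives $\operatorname{rad}(\gamma)\le C\ell^{-1/(n-1)}$ for every $\gamma$. We do not determine the optimal exponent.

**Corollary C.** Every class in $H_1(M;\mathbb Z)$ contains infinitely many simple closed geodesics. Every probability measure on $SM$ invariant under the geodesic flow is a weak-* limit of normalized length measures on simple closed geodesics.

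### Method

One step resembles the way tubes are certified in [GT]. One lists the deck transformations that could produce a short ortholine, and records each ortholine together with the positions of its two feet. Gabai and Trnkova do this by computer for individual geodesics. We list close returns for all rays from a point at once. When a ray is moved, its later foot moves faster than its earlier foot. Each deck transformation therefore produces a short ortholine only near a *curve* of directions (Section 4).

In variable curvature, closed geodesics are counted by a measure on directions that is generally singular. The main difficulty is to show that it gives little mass to neighbourhoods of smooth curves. The geodesic flow is not conformal, so smooth curves need not become straight under magnification. Finite length is not enough either, since a doubling measure can charge a rectifiable curve [GKS]. Section 3 uses derivatives of high order to find holes at about half of all scales.

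The passage from rays to closed geodesics in Section 5 follows the same scheme as [LM]. Theorem B uses the Lovász local lemma.

## 2. Geometry of large spheres

Rescale the metric so that the curvature is at most $-4$. Constants may depend on $M$ and on the doubling constants of the measures below. They never depend on base points, directions or times. "Bounded derivatives" means a bound of this kind for each order.

Fix $o\in X$. Put $f=d(o,\cdot)$, $N=\nabla f$ and $H=\nabla^2f$. We have $HN=0$. By Hessian comparison, there is a constant $b$ such that $2\le H\le b$ on $N^\perp$ wherever $f\ge1$.

Let $S$ be the unit sphere of $T_oX$, let $c_v(t)=\exp_o(tv)$, and let $\operatorname{pr}:X\setminus\{o\}\to S$ be the direction map. Pull back to $S$ the Riemannian metric of the sphere $\{f=t\}$. Denote the resulting distance by $d_t$ and its balls by $B_t(v,R)$. The Hessian bounds give
$$e^{2(t-s)}d_s\le d_t\le e^{b(t-s)}d_s\qquad(1\le s\le t),\tag{1}$$
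and the same inequalities for lengths of tangent vectors. Inward radial projection decreases length, so
$$B_t(v,R)\subset\operatorname{pr}B(c_v(t),R)\subset B_{t-R}(v,R)\qquad(t\ge R+1).\tag{2}$$

**Lemma 1.** For every $k\ge1$, we have $|\nabla^kf|\le C_k$ on $\{f\ge1\}$.

*Proof.* The cases $k=1,2$ are given above. Let $k\ge3$ and $Y=\nabla^kf$. Differentiate $|\nabla f|^2=1$ a total of $k$ times and commute derivatives. This gives
$$\nabla_NY+\mathcal HY=E,\qquad (\mathcal HY)(e_1,\dots,e_k)=\sum_iY(e_1,\dots,He_i,\dots,e_k).$$
Here $E$ is a universal polynomial in the curvature tensor, its derivatives, and the tensors $\nabla^jf$ with $1\le j<k$. It is bounded by induction.

The eigenvalues of the symmetric operator $\mathcal H$ are sums of $k$ eigenvalues of $H$. Thus $\mathcal H\ge2$ on the orthogonal complement of $N^{\otimes k}$. The tensor $Y$ lies in this complement, because $Y(N,\dots,N)=(f\circ c_v)^{(k)}=0$. Along each ray we therefore have
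$$\tfrac12\tfrac{d}{dt}|Y|^2\le-2|Y|^2+C|Y|.$$
On $\{f=1\}$, the norm $|Y|$ is bounded independently of $o$, since $M$ is compact. The lemma follows. ∎

### Charts

Let $U(a)$ be the open ball of radius $a$ about $0$ in $\mathbb R^{n-1}$. For $t\ge2$, let $\varphi_{v,t}$ be the exponential map of $(S,d_t)$ at $v$, written in an orthonormal basis. Put
$$\Theta_{v,t}(y,u)=c_{\varphi_{v,t}(y)}(t+u).$$

In normal coordinates of $X$ at $c_v(t)$, Lemma 1 shows that $N$ has bounded derivatives. It also shows that $\{f=t\}$ is locally a graph of fixed size with bounded derivatives. By the inverse function theorem and smooth dependence for ODEs, we can fix $\rho\in(0,1)$ such that the following hold for $U=U(\rho)$.

* The map $\varphi_{v,t}:U\to B_t(v,\rho)$ is a $\frac32$-bi-Lipschitz diffeomorphism.
* The map $\Theta_{v,t}$ is a chart of $X$ on $U\times(-\rho,\rho)$. It and its inverse have bounded derivatives, and its derivative at $0$ is an isometry.
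* For $|t-s|\le1$, the transition maps $\varphi_{w,s}^{-1}\varphi_{v,t}$ have bounded derivatives where defined.

For fixed $v$ and $2\le s\le t$, put $\psi_{s,t}=\varphi_{v,s}^{-1}\varphi_{v,t}:U\to U$. By (1), we have $|\psi_{s,t}(y)|\le e^{-2(t-s)}|y|$, and the singular values of $D\psi_{s,t}(0)$ lie in $[e^{-b(t-s)},e^{-2(t-s)}]$. Also $|D\psi_{t,t+1}|\le\frac94e^{-2}<\frac13$ on $U$.

Given an integer $k\ge2$ and $\theta\in(0,1)$, define a seminorm on functions on $U$ by
$$\|G\|=\max_{1\le i\le k}\theta^i\sup_U|D^iG|.$$
The chain rule gives
$$|D^i(G\circ\psi_{t,t+1})|\le3^{-i}\sup|D^iG|+C_k\sum_{1\le j<i}\sup|D^jG|.$$
Hence we can choose $\theta=\theta(k)$ so small that
$$\|G\circ\psi_{t,t+1}\|\le e^{-1}\|G\|.\tag{3}$$
Applying this repeatedly to coordinate functions, for each $k$, gives
$$|D^i\psi_{s,t}|\le C_ie^{-(t-s)}\qquad(i\ge1,\ 2\le s\le t).\tag{4}$$

## 3. Doubling measures avoid smooth curves

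Call a probability measure $\nu$ on $S$ *doubling* if, for all $0<a<R$, there is $C$ such that
$$\nu(B_t(v,R))\le C\nu(B_t(v,a))\qquad(v\in S,\ t\ge2).$$

The next proof uses mean porosity, in the spirit of Koskela and Rohde [KR], and nested cubes of the kind constructed by Christ [C].

**Lemma 2.** Let $\nu$ be doubling. There are $k,C,\alpha_1>0$ with the following property. Suppose $G:U\to\mathbb R$ is smooth, $|DG|\ge1$, and $|D^iG|\le K$ for $1\le i\le k$. For $v_0\in S$ and $t\ge2$, put
$$Z=\varphi_{v_0,t}\{y\in U(\rho/2):G(y)=0\}.$$
Then, for $0<\eta\le1$,
$$\nu\{w:d_t(w,Z)<\eta\}\le CK^C\eta^{\alpha_1}\,\nu(B_t(v_0,1)).$$

*Proof.* **Step 1: flat functions shrink very fast.** Fix an integer $k\ge2b+1$ and the corresponding seminorm. Call a function $F$ on $U$ *flat* if
$$|D^iF(0)|\le\delta\|F\|\qquad(1\le i<k),$$
where $\delta$ will be chosen shortly.

Let $F$ be flat with $\|F\|=1$, and let $q\ge1$ be an integer. On the image of $\psi_{s,s+q}$, Taylor's theorem gives
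$$|D^jF|\le C(\delta+e^{-q(k-j)})\qquad(1\le j\le k).$$
In the chain rule for $F\circ\psi_{s,s+q}$, each occurrence of $D^jF$ is multiplied by $j$ derivatives of $\psi_{s,s+q}$. By (4),
$$\|F\circ\psi_{s,s+q}\|\le C'(\delta+e^{-kq}),$$
where $C'$ is independent of $q$ and $\delta$. Fix $q$ with $e^q\ge2C'$, and set $\delta=e^{-kq}$. Then
$$F\text{ flat}\quad\Longrightarrow\quad\|F\circ\psi_{s,s+q}\|\le e^{-2bq}\|F\|.\tag{5}$$

**Step 2: many scales are not flat.** Put $t_j=t+1+jq$. For $v\in Z$, define
$$G_j=G\circ\varphi_{v_0,t}^{-1}\circ\varphi_{v,t_j}.$$
By (1), these functions are defined on all of $U$. They satisfy $G_{j+1}=G_j\circ\psi_{t_j,t_{j+1}}$, and
$$\|G_0\|\le CK,\qquad \|G_L\|\ge\theta|DG_L(0)|\ge C^{-1}e^{-bqL}.$$
Suppose that $p$ of the functions $G_0,\dots,G_{L-1}$ are flat. Then (3) and (5) give $e^{-bqL}\le CKe^{-2bqp}$. Hence at least
$$L/2-C\log(2K)\tag{6}$$
of these functions are not flat.

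**Step 3: cubes.** Fix $L$. For $0\le j\le L$, choose a maximal $1$-separated subset $A_j$ of $(S,d_{t_j})$. Send each point of $S$ to a $d_{t_L}$-nearest point of $A_L$. Send each point of $A_{j+1}$ to a $d_{t_j}$-nearest point of $A_j$. Break ties by fixed orderings. The points of $S$ eventually sent to $a\in A_j$ form the *cube* $Q$ of generation $j$ with centre $a$.

The cubes form nested partitions of $S$. By (1), a point is within $d_{t_j}$-distance $\sum_{i\ge1}e^{-2i}<1/4$ of its image in $A_{j+1}$. Consequently
$$B_{t_j}(a,1/4)\subset Q\subset B_{t_j}(a,2).\tag{7}$$

**Step 4: a non-flat scale gives a hole.** We claim that there is a constant integer $m$ with the following property. If $v\in Z$, $j\le L-m$, and $G_j$ is not flat, then the generation-$j$ cube containing $v$ contains a generation-$(j+m)$ cube disjoint from $Z$.

Normalize $\|G_j\|=1$. For some $1\le i<k$ we have $|D^iG_j(0)|>\delta$. Since $|D^{i+1}G_j|\le\theta^{-k}$, there is a constant $\delta'\in(0,\rho/2)$ such that $|D^iG_j|\ge\delta/2$ on $U(\delta')$.

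By (1) and (7), there is a constant $m_1$ such that the generation-$(j+m_1)$ cube containing $v$ lies in $\varphi_{v,t_j}(U(\delta'))$. By the same estimates, this cube contains the image of a Euclidean ball $U'$ of constant radius.

The ball $U'$ contains a ball of some smaller constant radius on which $G_j$ has no zero. Otherwise we would obtain a sequence of functions on a fixed ball, bounded in $C^k$, with increasingly dense zeros and with $|D^i|\ge\delta/2$ for a fixed $i<k$. By Arzelà–Ascoli, a subsequence would converge to zero in $C^{k-1}$, which is a contradiction.

By (1) and (7) again, the image of the zero-free ball contains a cube of generation $j+m$, for a constant $m\ge m_1$. This proves the claim.

**Step 5: the measure estimate.** Call a cube of generation $j\le L-m$ *holed* if it contains a generation-$(j+m)$ cube disjoint from $Z$. By doubling, (1) and (7), that subcube carries at least a fixed fraction $\varepsilon_0\in(0,1)$ of its measure.

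Let $Z_L$ be the union of the generation-$L$ cubes meeting $Z$. By (6) and Step 4, each point of $Z_L$ lies in at least
$$p_0=\frac{L/2-C\log(2K)-m}{m}$$
holed cubes whose generations belong to a single residue class modulo $m$. All cubes containing that point meet $Z$.

Fix a residue class and reveal, in order, the cubes of a $\nu$-random point in those generations. Whenever the current cube is holed, the next one misses $Z$ with conditional probability at least $\varepsilon_0$. The generation-$0$ cubes meeting $Z$ lie in $B_t(v_0,5)$. Summing over residue classes gives
$$\nu(Z_L)\le m(1-\varepsilon_0)^{p_0}\,\nu(B_t(v_0,5)).\tag{8}$$

By doubling, we may assume $\eta\le e^{-b}$. Take the largest $L$ with $\eta e^{b(1+qL)}\le1$. By (1) and (7), the set $\{d_t(\cdot,Z)<\eta\}$ is covered by the balls $B_{t_L}(a,3)$ about the centres of the cubes forming $Z_L$. Its measure is therefore at most $C\nu(Z_L)$. Since $L\ge(bq)^{-1}\log(1/\eta)-C$, the lemma follows from (8). ∎

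Say that a doubling measure $\nu$ has *curve exponent* $\alpha$ if
$$\nu\{w:d_t(w,\varphi_{v,t}(z[-1,1]))<\eta\}\le C\eta^\alpha\,\nu(B_t(v,1))\tag{9}$$
for all $v\in S$, $t\ge2$, $0<\eta\le1$, and all smooth curves $z:[-2,2]\to U(\rho/4)$. Here $C$ may depend on $z$ only through bounds for its derivatives. The velocity of $z$ is allowed to vanish.

**Proposition 3.** Every doubling measure has a positive curve exponent.

*Proof.* By *mass* we mean $\nu$ divided by $\nu(B_t(v,1))$. We work in the chart $\varphi_{v,t}$ and may assume that $\eta$ is small. Lemma 2, applied to an affine function, shows that a small ball of radius $\xi$ centred on the curve has mass at most $C\xi^{\alpha_1}$. Let $\xi\ge\eta$ be small, and split the parameters into two sets.

*Parameters with $|z'|\le\xi$.* We use polynomial approximation, as in Yomdin's work [Y]. Fix an integer $p\ge2/\alpha_1$ and cut $[-1,1]$ into $\lceil\xi^{-1/p}\rceil$ equal intervals. On each, $z'$ is within $C_0\xi$ of a Taylor polynomial $\Pi$ of degree less than $p$.

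The set $\{|\Pi|\le(C_0+1)\xi\}$ contains the parameters in question and consists of at most $2p$ intervals. On each of these, $|z'|\le(2C_0+1)\xi$, so its image has diameter $O(\xi)$. The $\eta$-neighbourhood of this part of the curve therefore has mass at most
$$C\xi^{\alpha_1-1/p}\le C\xi^{\alpha_1/2}.$$

*Parameters with $|z'|>\xi$.* Cover them by $O(1/\xi)$ intervals $I$ of length $\xi/C$. For $C$ large, after rotating coordinates separately for each $I$, we have $z_1'\ge\xi/2$ on the tripled interval $3I$.

Since $n-1\ge2$, there is a second coordinate. On $3I$ we can write $z_2=\chi(z_1)$, where the derivatives of $\chi$ up to order $k$ are at most $C\xi^{-C}$. The interval $z_1(3I)$ contains the $(\xi^2/C)$-neighbourhood of $z_1(I)$. A cutoff therefore extends $\chi|_{z_1(I)}$ to $\mathbb R$ with bounds of the same form.

Apply Lemma 2 to $G(y)=y_2-\chi(y_1)$ and sum over $I$. The $\eta$-neighbourhood of this part has mass at most $C\xi^{-C_1}\eta^{\alpha_1}$, for a constant $C_1\ge\alpha_1$.

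Taking $\xi=\eta^{\alpha_1/(2C_1)}$ makes both bounds positive powers of $\eta$. ∎

**Lemma 4.** Normalized Lebesgue measure $\lambda$ on $S$ is doubling and has curve exponent $n-2$. The constants are independent of $o$.

*Proof.* The Riemannian volume of $(S,d_t)$ is $J_t\lambda$, where
$$\log J_t(v)=\log J_1(v)+\int_1^t\Delta f(c_v(u))\,du.$$
By Lemma 1 and (1), the integrands for $v$ and $w$ differ by at most $Ce^{-2(t-u)}d_t(v,w)$. Hence $J_t$ varies by a bounded factor on each $d_t$-ball of fixed radius.

The spheres have uniformly bounded geometry, so such a ball has Riemannian volume comparable to $1$. The $\eta$-neighbourhood of a curve of bounded length is covered by $O(1/\eta)$ balls of radius $2\eta$, so it has Riemannian volume $O(\eta^{n-2})$. Both assertions follow. ∎

## 4. Close returns lie near curves

A geodesic arc $c:I\to X$ has an *$\eta$-return* if
$$d(c(t),g\,c(s))\le\eta$$
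for some $s,t\in I$ and some $g\in\Gamma\setminus\{1\}$. An arc in $M$ has an $\eta$-return if its lifts do.

**Proposition 5.** If $\nu$ has curve exponent $\alpha$, then for $T\ge2$ and $\eta>0$,
$$\nu\{v:c_v|_{[2,T]}\text{ has an }\eta\text{-return}\}\le CT^2\eta^\alpha.$$

For Liouville measure in constant curvature, the corresponding estimate is due to [LM].

*Proof.* We may assume that $\eta$ is smaller than any fixed constant. Replacing $g$ by $g^{-1}$ if necessary, we may take $s\le t$.

Call $x=c_v(t)$ a *witness for $g\ne1$* if $d(x,g\,c_v(s))\le\eta$ for some $s\in[2,t]$. Let $\ell_0$ be the systole of $M$. Since $g$ moves every point by at least $\ell_0$,
$$t-s\ge\ell_0-\eta\ge\ell_0/2.\tag{10}$$

**Claim.** There is a constant $\delta_0>0$ such that, if $x=c_v(t)$ is a witness for $g$, then the directions of all witnesses for $g$ in $B(x,\delta_0)$ have $\nu$-measure at most $C\eta^\alpha\nu(B_t(v,1))$.

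To prove this, choose $s$ for the witness $x$. Let $\pi:\mathbb R^{n-1}\times\mathbb R\to\mathbb R^{n-1}$ be the projection. On a ball of fixed radius about $0\in\mathbb R^n$, define
$$\Xi(y,u)=\pi\,\Theta_{v,s}^{-1}\big(g^{-1}\Theta_{v,t}(y,u)\big)-\psi_{s,t}(y).$$
By the chart estimates and (4), $\Xi$ has bounded derivatives. Moreover,
$$D\Xi(0)=\pi O_1-D\psi_{s,t}(0)\,\pi+O(\eta)$$
for an orthogonal matrix $O_1$. By (10), $|D\psi_{s,t}(0)|\le e^{-\ell_0}$. For small $\eta$, all $n-1$ singular values of $D\Xi(0)$ are therefore at least $(1-e^{-\ell_0})/2$.

Let $l:\mathbb R^n\to\mathbb R$ be the orthogonal coordinate along $\ker D\Xi(0)$. By the inverse function theorem, $(\Xi,l)$ is a uniformly bi-Lipschitz diffeomorphism on a ball of fixed radius, and its inverse has bounded derivatives. For a small constant $a>0$, the formula
$$z(\tau)=\pi\,(\Xi,l)^{-1}(\Xi(0),a\tau),\qquad|\tau|\le2,$$
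thus defines a curve in $U(\rho/4)$ with bounded derivatives.

Now let $x'=\Theta_{v,t}(y,u)\in B(x,\delta_0)$ be a witness for $g$, with direction $v'=\varphi_{v,t}(y)$ and earlier time $s'$. The point $c_{v'}(s')$ is within $\delta_0+2\eta$ of $c_v(s)$, and
$$c_{v'}(s')=\Theta_{v,s}(\psi_{s,t}(y),s'-s).$$
This point is within $\eta$ of $g^{-1}x'$. Hence $|\Xi(y,u)|\le C\eta$. In particular, $|\Xi(0)|\le C\eta$.

For small $\delta_0$ we also have $|l(y,u)|\le a$. It follows that $y$ is within $C\eta$ of $z[-1,1]$. The claim now follows from (9).

It remains to enumerate the possible deck transformations. For each integer $j\in[2,T]$, choose a maximal $1$-separated set $V_j$ in $(S,d_j)$. For $w\in V_j$, consider the box
$$\{c_v(t):v\in B_j(w,1),\ j\le t\le j+1\}.$$
These boxes have bounded diameter and cover $\{2\le f\le T\}$.

If this box contains a witness for $g$, then $g^{-1}c_w(j)$ is within bounded distance of the segment $c_w[0,j]$. Orbits of $\Gamma$ are $\ell_0$-separated, so there are at most $Cj$ such elements $g$.

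For each such $g$, boundedly many $\delta_0$-balls centred at witnesses in the box cover all its witnesses in the box. By the claim and doubling, the directions of all witnesses in the box have measure at most
$$Cj\eta^\alpha\,\nu(B_j(w,1/2)).$$
For fixed $j$, the balls $B_j(w,1/2)$ are disjoint. Summing over $w$ and then over $j$ proves the proposition. ∎

## 5. Proof of Theorem A and Corollary C

We use three standard facts from [PPS, Chapters 3, 6 and 9]. Identify $\partial X$ with $S$.

1. If two geodesic segments in $X$ have corresponding endpoints within distance $R$, their integrals of $\Phi$ differ by $O_R(1)$.
2. (Shadow lemma of Sullivan and Mohsen.) There is a probability measure $\nu$ on $S$ such that, for each large $R$, the directions of rays meeting $B(go,R)$ have measure $\asymp_R\exp\int_o^{go}(\Phi-P)$, uniformly in $g\in\Gamma$.
3. (Margulis for $\Phi=0$, and its weighted extension.) We have $\sum_{\gamma\in\mathcal P(T)}\exp\int_\gamma\Phi\sim e^{PT}/(PT)$.

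By (1), (2) and cocompactness, $B_t(v,R)$ contains one shadow as in Fact 2 and is contained in another. In both cases $go$ can be taken at distance $O_R(1)$ from $c_v(t)$. Therefore
$$\nu(B_t(v,R))\asymp_R\exp\int_0^t\big(\Phi(c_v'(u))-P\big)\,du.\tag{11}$$
In particular, $\nu$ is doubling. By Proposition 3 it has a curve exponent $\alpha>0$.

If $M$ is locally symmetric, then $J_t$ is independent of $v$ and comparable to $e^{ht}$. In that case $\lambda$ satisfies (11) for $\Phi=0$, and we use $\nu=\lambda$ and $\alpha=n-2$.

Let $j$ be a large integer. Let $\mathcal B_j$ be the set of closed geodesics with length in $(j-1,j]$ and tube radius at most $r$. Take $\gamma\in\mathcal B_j$, of length $\ell$, and a unit-speed lift $A$. The stabilizer of $A$ is generated by an element $g_0$ with $g_0A(t)=A(t+\ell)$.

There are $s,t$ and $g\notin\langle g_0\rangle$ with $d(A(t),gA(s))\le2r$. Multiplying $g$ by powers of $g_0$, and exchanging the two points if necessary, we may assume $0\le t-s\le\ell/2$.

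For each $u\in[s-\ell/4,s-\ell/8]$, choose $a_u\in\Gamma$ with $d(a_uA(u),o)\le\operatorname{diam}M$. Put
$$g_u=a_ug_0a_u^{-1},\qquad B_u=B_j(\operatorname{pr}(g_uo),1).$$
For $v\in B_u$, the segments $c_v[0,j]$ and $a_uA[u,u+\ell]$ have corresponding endpoints within bounded distance. By (11) and Fact 1,
$$\nu(B_u)\asymp e^{-Pj}\exp\int_\gamma\Phi.\tag{12}$$

The points $a_uA(s)$ and $a_uA(t)$ are at least $\ell/8$ from both ends of their segment. By CAT($-1$) comparison, each is within $Ce^{-\ell/8}$ of $c_v[2,j]$. Thus, for every $v\in B_u$, the arc $c_v|_{[2,j]}$ has an $\eta$-return with
$$\eta=2r+Ce^{-j/8}.$$

Choose $\asymp j$ values of $u$, spaced more than $2\operatorname{diam}M$ apart. The resulting elements $g_u$ are distinct. Indeed, $g_u=g_{u'}$ implies $a_u^{-1}a_{u'}\in\langle g_0\rangle$, so $u-u'$ is within $2\operatorname{diam}M$ of $\ell\mathbb Z$. For our choices this forces $u=u'$.

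Different closed geodesics give non-conjugate elements. Also, $v\in B_u$ implies that $g_uo$ is within bounded distance of $c_v(j)$. Hence the balls obtained from all $\gamma\in\mathcal B_j$ have bounded overlap. Proposition 5 and (12) now give
$$j\,e^{-Pj}\sum_{\gamma\in\mathcal B_j}\exp\int_\gamma\Phi\le Cj^2(r^\alpha+e^{-\alpha j/8}).$$

Take $\kappa=\min(\alpha/8,P/2)$ and sum over $j\le\lceil T\rceil$, absorbing the finitely many short geodesics into the constant. The geodesics in $\mathcal P(T)$ with tube radius at most $r$ have total weight at most
$$CTe^{PT}(r^\alpha+e^{-\kappa T}).$$
Dividing by the asymptotic in Fact 3 proves the inequality in Theorem A. Taking $r=0$ and $\Phi=0$ gives the count of simple closed geodesics. ∎

*Proof of Corollary C.* Adachi and Sunada [AS] proved that the closed geodesics in any fixed integral homology class have exponential growth rate $h$. By Theorem A, the non-simple ones have smaller growth rate. This proves the first assertion.

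Measures on closed orbits are dense among invariant probability measures [S]. It therefore suffices to approximate the measure on one closed orbit $\mathcal O\subset SM$.

Let $\Phi_k=1-k\operatorname{dist}(\cdot,\mathcal O)$. Its pressure is at least $1$, by the variational principle. By Theorem A and Fact 3, for large $T$ the simple closed geodesics with length in $[T/2,T]$ have total weight at least $1$, and there are at most $e^{hT}$ of them. One of them, $\gamma_k$, therefore satisfies $\int_{\gamma_k}\Phi_k\ge-hT$.

The average of $\operatorname{dist}(\cdot,\mathcal O)$ along $\gamma_k$ is at most $(1+2h)/k$. Every weak-* limit of the corresponding measures is invariant and supported on $\mathcal O$, so it is the orbit measure. ∎

## 6. Proof of Theorem B

### Two tools

We use the symbolic coding of Bowen [B] and Bowen–Ruelle [BR]. There are a mixing two-sided subshift of finite type $(\Sigma,\sigma)$, a positive Hölder function $\tau$ on $\Sigma$, and unit-speed geodesics $c_x$ in $M$ for $x\in\Sigma$, such that:

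* the map $x\mapsto c_x'(0)$ is Hölder, and $c_{\sigma x}(u)=c_x(u+\tau(x))$;
* for a mixing Gibbs measure $\mu$ on $\Sigma$, the map $(x,u)\mapsto c_x'(u)$ sends $\mu\otimes du$, restricted to $0\le u<\tau(x)$, to a multiple of the Liouville probability measure $\Lambda$.

Write $[w]$ for the cylinder of a word $w$. The Gibbs property gives
$$\mu[ww']\asymp\mu[w]\,\mu[w']\quad\text{whenever }ww'\text{ is admissible}.\tag{13}$$

We also use the lopsided Lovász local lemma [ES], in the following form. Suppose finitely many events are the vertices of a graph of maximum degree at most $d$, where $d\ge1$. Suppose each event has probability at most $p$ conditional on the failure of any collection of other, non-adjacent events. If $4pd\le1$, then with positive probability no event occurs. Indeed, induction on the size of an arbitrary collection bounds the probability of an event, conditional on the failure of that collection, by $p/(1-2pd)\le2p$.

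### A random closed orbit

Let $m$ be a large integer, and put
$$W=\lceil C_0\log m\rceil,\qquad r=\Big(\frac{\varepsilon}{mW^2}\Big)^{1/(n-2)}.$$
The constant $\varepsilon>0$ will be chosen below.

The *$i$-th block* of $x\in\Sigma$ is $x_{iW}\cdots x_{(i+1)W-1}$. Let $a_i(x)$ be the corresponding arc of $c_x$. Its length is comparable to $W$.

Suppose $x$ and $x'$ agree on blocks $i-1,\dots,j+1$. By Hölder continuity, their arcs $a_i\cdots a_j$ can be parametrized, symbol by symbol, to stay within $Ce^{-W/C}$ of each other. Fix $C_0$ so that this is at most $m^{-2}$, and hence at most $r$, for large $m$. For large $m$ the arcs also have lifts that stay within $r$. A $2r$-return for one then gives a $4r$-return for the other.

Choose $x$ at random among the sequences with $\sigma^{mW}x=x$, with probability proportional to $\mu[x_0\cdots x_{mW-1}]$. Index its blocks by $\mathbb Z/m$. Define the following bad events.

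* $E_i$: some $x'\in\Sigma$ agreeing with $x$ on blocks $i-1,\dots,i+5$ has a $2r$-return on $a_i(x')\cdots a_{i+4}(x')$.
* $E_{ij}$, for $i,j$ at cyclic distance at least $5$: some $x',x''\in\Sigma$, agreeing with $x$ on blocks $i-1,i,i+1$ and $j-1,j,j+1$ respectively, satisfy $d_M(a_i(x'),a_j(x''))\le2r$.

Each event depends only on the listed blocks, which we call its *support*. A support consists of one window of consecutive blocks, or of two separated windows. Join two events when their supports meet. The resulting graph has degree at most $C_2m$.

### Probabilities of the bad events

Condition on all symbols outside the support of an event. By (13), the conditional weight of an admissible filling is comparable, up to normalization, to $\mu[w]$ for one window and to $\mu[w]\mu[w']$ for two. This also holds when a window crosses the index $0$.

The normalizing sums are bounded below. Indeed, for a window of length $L$ between symbols $e$ and $e'$, the sum of $\mu[w]$ over admissible fillings is at least
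$$\mu\{x_{-1}=e,\ x_L=e'\}.$$
By mixing, this is bounded below for large $L$. The conditional law of the filling is therefore at most a constant times its law under $\mu$, or under $\mu\otimes\mu$ for two windows.

If a filling causes $E_i$, then every sequence in its cylinder has a $4r$-return on the five central arcs. Passing from $\mu$ to $\Lambda$, the conditional probability of $E_i$ is at most
$$C\,\Lambda\{v\in SM:c_v|_{[-C,CW]}\text{ has a }4r\text{-return}\}\le CW^2r^{n-2}.$$
Here $c_v$ is the geodesic with initial vector $v$. For the last inequality, use flow invariance to make the time interval start at $2$. Then apply Proposition 5 and Lemma 4 at each base point, and integrate over $M$.

Similarly, the conditional probability of $E_{ij}$ is at most a constant times the probability that two independent Liouville-random arcs of length $CW$ come within $4r$ of each other. Sample each arc at time intervals $r$. Each sample point is uniformly distributed in $M$, and samples from different arcs are independent. If the arcs come within $4r$, some pair of samples is within $6r$. The probability is therefore at most
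$$C(W/r)^2r^n=CW^2r^{n-2}.$$

Every bad event thus has conditional probability at most
$$p=C_3W^2r^{n-2}=C_3\varepsilon/m,$$
whatever the symbols outside its support. Non-adjacent events depend only on those symbols. The constants $C_2$ and $C_3$ do not depend on $\varepsilon$. With $\varepsilon=1/(4C_2C_3)$, the local lemma gives a periodic sequence $x$ for which no bad event occurs.

### The tube

The geodesic $c_x$ has period
$$\ell=\sum_{i=0}^{mW-1}\tau(\sigma^ix)\asymp mW.$$
Let $A$ be a lift, and let $g_0\in\Gamma$ satisfy $g_0A(t)=A(t+\ell)$. Suppose that $d(A(t),gA(s))\le2r$ for some $g\in\Gamma$.

Since no $E_{ij}$ occurs, the times $s$ and $t$ belong to arcs whose indices have cyclic distance at most $4$. Translate $s$ and $t$ by multiples of $\ell$ so that both lie in the time interval of some arc $a_i\cdots a_{i+4}$. This replaces $g$ by $g_0^{k}gg_0^{k'}$ for some integers $k,k'$. Since $E_i$ does not occur, this element is the identity. Hence $g\in\langle g_0\rangle$.

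It follows that the stabilizer of $A$ is $\langle g_0\rangle$, and that every other translate of $A$ is at distance greater than $2r$ from $A$. So $c_x$ defines a primitive simple closed geodesic of length $\ell$ with tube radius greater than $r$.

Finally, $\ell\asymp m\log m$ and $mW^2\asymp\ell\log\ell$, so $r\asymp(\ell\log\ell)^{-1/(n-2)}$. Every large integer $m$ is allowed, so we can arrange $\ell\in[T,CT]$. ∎
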